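\documentclass[12pt]{article}
\usepackage[a4paper,margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\foc}{\mathfrak{foc}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\bG}{\mathbf G}
\newcommand{\bC}{\mathbf C}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bO}{\mathbf O}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\itm}[1]{\par\smallskip\noindent{\bf #1.}}

\begin{document}

\begin{center}{\Large\bf Blocks whose height zero characters\\ are irreducible modulo $p$}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

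\bigskip{\noindent\small{\bf Abstract}
Let $p$ be any prime and let $b$ be a $p$-block of a finite group. We prove that $b$ is nilpotent if and only if each of its height zero characters remains irreducible modulo $p$. This confirms a characterization suggested by Malle and Navarro. The main ingredient concerns quasisimple groups, for which a weak form of the hypothesis forces all irreducible Brauer characters of the block into one automorphism orbit. As applications, we answer a question of Kessar, Linckelmann and Navarro on the height zero quotient of a block algebra, and we detect nilpotency from one column of the decomposition matrix and the focal subgroup.}

\section{Introduction}

Nilpotent blocks are defined by a condition on Brauer pairs \cite{BP}, and it is a basic problem to recognize them from their representations. In a nilpotent block, every character of height zero is irreducible modulo $p$. This paper proves the converse.

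Malle and Navarro singled out this property in \cite[Section~2]{MN} as one that might be equivalent to nilpotency. They proved the equivalence for principal blocks, using a theorem of Pahlings \cite{Pa}, and for blocks with a normal defect group. For abelian defect groups it follows from work of Okuyama and Tsushima \cite{OT} together with \cite[Theorem~1.1]{KM1}. As far as we know, the general case was open both for $p$-solvable and for quasisimple groups. The paper \cite{MN} also proposes a characterization by equality of the height zero degrees, which was verified for quasisimple groups in \cite{KM1}. The present problem is different. Its hypothesis allows several irreducible Brauer characters of unrelated degrees, linked to each other only through characters of positive height.

We work over a complete discrete valuation ring $\cO$ of characteristic zero, large enough for the groups that occur, whose residue field $k$ is algebraically closed of characteristic $p$. We write $\Irr_0(b)$ for the set of height zero characters of a block $b$, and $\chi^0$ for the restriction of $\chi$ to the $p$-regular elements.

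\begin{thm}\label{Main}
Let $b$ be a block of a finite group $G$. Then $b$ is nilpotent if and only if $\chi^0\in\IBr(b)$ for every $\chi\in\Irr_0(b)$.
\end{thm}

Irreducibility modulo $p$ is lost on passing to a normal subgroup. Jiang, Zhang and Zhou \cite{JZZ} met the same obstacle for blocks with one simple module. They replaced uniqueness of the Brauer character by transitivity of the automorphism group and, extending \cite{MNS}, described the blocks of quasisimple groups with this weaker property. Their results were later used in \cite{ZZ} to show that Morita equivalences over $k$ preserve nilpotency. We apply their idea to the constituents of one ordinary character at a time.

Let $X$ be a quasisimple group whose center is a $p'$-group, let $c$ be a block of $X$, and fix a Sylow $p$-subgroup $R$ of $\Out(X)_c$. Since $|R|$ is prime to $|\bZ(X)|$, there is a unique extension $X.R$ inducing $R$. We call $\theta\in\Irr_0(c)$ \emph{admissible} if it extends to $X.R$. We call $\theta$ \emph{$\Aut$-irreducible} if a projective representation of $X\rtimes\Aut(X)_\theta$ associated with $\theta$ is irreducible modulo $p$.

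\begin{prop}\label{Quasi}
Let $c$ be a faithful block of a quasisimple group $X$ whose center is a $p'$-group. If every admissible character of $c$ is $\Aut$-irreducible, then $\IBr(c)$ is a single $\Aut(X)_c$-orbit.
\end{prop}

The proof of Theorem~\ref{Main} has three parts. First, Proposition~\ref{Quasi} and the results of \cite{JZZ} allow us to remove all components by Morita equivalences. Second, we treat groups without components by local arguments, which need a large orbit theorem only for nilpotent groups. Third, we prove Proposition~\ref{Quasi}. For this we refine a congruence of \cite{KLN} and, for groups of Lie type, use the fact that $\chi^0$ determines the degree polynomial of $\chi$.

Our first application concerns the structure of block algebras. By \cite{OT}, a block is Morita equivalent to a commutative algebra exactly when it is nilpotent with abelian defect groups. Let $e_0$ be the sum of the primitive central idempotents of the characters in $\Irr_0(b)$. Kessar, Linckelmann and Navarro \cite[Remark~1.3]{KLN} asked for a characterization of the blocks whose quotient $\cO Ge_0$ is Morita equivalent to a commutative symmetric algebra.

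\begin{thm}\label{Main1}
The algebra $\cO Ge_0$ is Morita equivalent to a commutative $\cO$-algebra if and only if $b$ is nilpotent. The commutative algebra is then symmetric.
\end{thm}

Our congruence also gives a version of \cite[Theorem~1.1]{KLN} that involves only one Brauer character. Its proof does not use the classification of finite simple groups.

\begin{thm}\label{Main2}
Let $b$ be a block with defect group $P$ and focal subgroup $\foc(b)$. Then $b$ is nilpotent if and only if
$\sum_{\chi\in\Irr_0(b)}d_{\chi\varphi}=|P:\foc(b)|$
for some $\varphi\in\IBr(b)$ of height zero.
\end{thm}

Section~2 reduces Theorem~\ref{Main} to Proposition~\ref{Quasi}. Section~3 proves the congruence and applies it to groups of Lie type in non-defining characteristic. Section~4 treats the other quasisimple groups and finishes the proof of Theorem~\ref{Main}. The applications are derived in Section~5.

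\section{Reduction of Theorem \ref{Main}}

We say that $b$ \emph{satisfies} (I) if $\chi^0\in\IBr(b)$ for all $\chi\in\Irr_0(b)$. A nilpotent block with defect group $P$ is Morita equivalent to $\cO P$, so it satisfies (I). The goal of this section is Proposition~\ref{Reduction}.

Basic Morita equivalences over $\cO$ preserve both (I) and nilpotency. Nilpotency also passes in both directions along normal subgroups of $p$-power index and along quotients by central subgroups. We use these facts freely, together with the following known results.

\begin{lem}\label{Known}
Let $b$ be a block of $G$ covering a block $c$ of $N\trianglelefteq G$.
\itm{2.1.1} {\rm(Fong--Reynolds and \cite{KP,PZ})} If $c$ is nilpotent with defect group $D$, then $b$ is basically Morita equivalent to a block of a group $L$ with a normal subgroup $D\times Z$, where $Z$ is a central $p'$-subgroup and $L/DZ\cong G_c/N$.
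\itm{2.1.2} {\rm(\cite[Theorem~4.4]{Mu})} If $c$ is $G$-invariant, then $\theta\in\Irr(c)$ lies under a member of $\Irr_0(b)$ if and only if $\theta$ has height zero and extends to $PN$ for some defect group $P$ of $b$.
\end{lem}

\begin{lem}\label{Orbit}
Let $X$ be quasisimple, let $\theta\in\Irr(X)$ be $\Aut$-irreducible, and let $\varphi$ be an irreducible constituent of $\theta^0$. Then the constituents of $\theta^0$ form one $\Aut(X)_\theta$-orbit, and $\theta(1)/\varphi(1)$ divides $|\Out(X)_\theta|$. If $\Out(X)_\theta$ is cyclic, then $\theta^0$ is multiplicity-free.
\end{lem}

\begin{proof}
The character $\theta$ extends to a finite central extension $\hat X$ of $X\rtimes\Aut(X)_\theta$, and the extension is irreducible modulo $p$. The group $C_{\hat X}(X)$ acts by scalars, and $\hat X/XC_{\hat X}(X)\cong\Out(X)_\theta$ is solvable. The assertions follow from Clifford theory for Brauer characters \cite[Chapter~8]{N1}.
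\end{proof}

\begin{lem}\label{Component}
Let $b$ be a block of $G$ satisfying {\rm(I)}. Let $N=X_1\cdots X_r$ be the product of a $G$-orbit of components, and assume that $b$ covers a $G$-invariant block $c_N$ of $N$. Let $c$ be the corresponding block of $X=X_1/\bO_p(X_1)$. Then every admissible character $\theta$ of $c$ is $\Aut$-irreducible.
\end{lem}

\begin{proof}
Let $P$ be a defect group of $b$. Set $\bar X_i=X_i/\bO_p(X_i)$, with corresponding block $c_i$, and $N_0=\bar X_1\times\cdots\times\bar X_r$. The kernel $Z$ of $N_0\to N/\bO_p(N)$ is a central $p'$-group. Hence the image of $P\cap N$ lifts uniquely to a $p$-subgroup of $N_0$. Amalgamating $N_0$ and $P/\bO_p(N)$ along this subgroup gives a group $Y\trianglerighteq N_0$ with $Y/Z\cong PN/\bO_p(N)$.

Choose one index $i$ from each $P$-orbit. Factor $N_Y(\bar X_i)$ by $\prod_{j\ne i}\bar X_j$ and then by the largest normal $p$-subgroup. The result is the extension of $\bar X_i$ by a $p$-subgroup of $\Out(\bar X_i)_{c_i}$. By Sylow's theorem, some identification of $(\bar X_i,c_i)$ with $(X,c)$ embeds it in $X.R$. So $\theta$, viewed as a character $\theta_i$ of $\bar X_i$, extends to $N_Y(\bar X_i)$ with the other factors in its kernel.

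The product of the tensor inductions of these extensions is a character of $Y$. It extends a character $\theta_N=\theta_1\otimes\cdots\otimes\theta_r$, in which each $\theta_j\in\Irr_0(c_j)$ is a copy of $\theta$. The character $\theta_N$ is trivial on $Z$, since the $c_j$ are covered by $c_N$. Thus $\theta_N\in\Irr_0(c_N)$ extends to $PN$. By 2.1.2 it lies under some $\chi\in\Irr_0(b)$. Let $\psi\in\Irr(G_{\theta_N})$ be the Clifford correspondent of $\chi$. Since $\chi^0$ is irreducible, so is $\psi^0$.

Take $\hat X$ as in the previous proof, and an $\cO\hat X$-lattice $V$ affording an extension of $\theta$. The group $G_{\theta_N}$ acts on $N_0$ through $\Aut(X)_\theta\wr\mathfrak S_r$. It therefore has a projective representation on $V^{\otimes r}$ associated with $\theta_N$, whose operators are scalar multiples of elements of $\hat X\wr\mathfrak S_r$. Then $\psi$ is afforded by $V^{\otimes r}\otimes U$ for a projective representation $U$ of $G_{\theta_N}/N$. A nonzero proper submodule $W$ of $k\otimes V$ would give a nonzero proper submodule $W^{\otimes r}\otimes U$ of the reduction. So $k\otimes V$ is simple.
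\end{proof}

\begin{lem}\label{Cover}
Let $c$ be a faithful block of a quasisimple group $X$. Assume that the corresponding block of $X/\bO_p(X)$ satisfies both the hypothesis and the conclusion of Proposition~\ref{Quasi}. Then there is a finite group $\tilde X\trianglerighteq X$ with the following properties.
\itm{2.4.1} The quotient $\tilde X/X$ is an abelian $p'$-group, and $\bZ(X)\le\bZ(\tilde X)$.
\itm{2.4.2} The action of $\Aut(X)_c$ on $X$ extends to an action on $\tilde X$, in which the inner automorphisms of $X$ act by conjugation.
\itm{2.4.3} The blocks of $\tilde X$ covering $c$ are nilpotent.
\end{lem}

\begin{proof}
If $c$ is nilpotent, take $\tilde X=X$. Otherwise \cite[Proposition~3.8 and the proofs of Lemmas~4.3 and~4.4]{JZZ} leave the two cases below. The Ree groups ${}^2G_2(q)$ with $p=2$ give no further case. Indeed, their nontrivial semisimple elements of odd order are regular, and their non-principal unipotent $2$-blocks have defect zero.

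In the first case, $X=S/Z$, where $S=\bG^F$ is a simply connected group of Lie type in non-defining characteristic. Moreover, for a regular embedding $S\trianglelefteq\tilde S$, the blocks of $\tilde S$ lying over $c$ are nilpotent. We have $\Aut(S)=(\tilde S\rtimes E)/\bZ(\tilde S)$, where $E$ is the group of field and graph automorphisms \cite[Theorem~2.5.1]{GLS}. So $\Aut(S)$ acts on $\tilde S$. Let $S^+/S$ be the Hall $p'$-subgroup of $\tilde S/S$, and take $\tilde X=S^+/Z$.

In the second case, $\bO_p(X)=1$, the defect groups have prime order, and $|\IBr(c)|=|\Out(X)_c|=2$ with $p$ odd. Here $2.\mathfrak A_6={\rm SL}_2(9)$ has been assigned to the first case. Choose a $2$-element $\sigma\in\Aut(X)_c$ that is not inner, and set $\tilde X=X\rtimes\langle\sigma\rangle$ and $C=C_{\tilde X}(X)$. Some $\theta\in\Irr(c)$ has both Brauer characters as constituents. By Lemma~\ref{Orbit} it is $\sigma$-invariant, so it extends to $\tilde X$, with $C$ acting by scalars. Hence $[C,\tilde X]\le\ker\theta=1$, which gives 2.4.1 and 2.4.2. Each block of $XC$ covering $c$ is $\sigma$-invariant, and $\sigma$ interchanges its two Brauer characters. So the blocks of $\tilde X$ covering $c$ have cyclic defect groups and one simple module, and are nilpotent.
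\end{proof}

Let $n(G)$ be the product of the orders of the nonabelian composition factors of $G$. It does not increase on passing to a section. The next construction is a form of the duality for crossed products \cite{CM}.

\begin{lem}\label{Duality}
Let $b$, $N$ and $c_N$ be as in Lemma~\ref{Component}. Assume that $X_1$ and its block admit a group $\tilde X$ satisfying {\rm 2.4.1--2.4.3}. Then $b$ is basically Morita equivalent to a block of a group $L$ with $n(L)<n(G)$.
\end{lem}

\begin{proof}
Write $N=X_1^r/Z$ and set $\tilde N=\tilde X^r/Z$. By 2.4.2, the action of $G$ on $N$ extends to $\tilde N$. So we may form the group
\[
\tilde G=(\tilde N\rtimes G)/\{(x^{-1},x)\mid x\in N\}=\tilde NG,
\]
in which $\tilde N\cap G=N$. Identify the coset space $\tilde G/G$ with the abelian $p'$-group $A=\tilde N/N$. Then $\tilde N$ acts on it by translations, and $G$ by automorphisms.

Let $Y$ be the group of $|A|$-th roots of unity. Let $W$ be the group of the functions $a\mapsto y\mu(a)$ on $A$, where $y\in Y$ and $\mu\in\Irr(A)$. Set $\Gamma=W\rtimes\tilde G$. Evaluation at $1\in A$ is a linear character $\epsilon$ of $W$ with stabilizer $W\rtimes G$, and it extends to this stabilizer trivially on $G$. Inflate $b$ to $W\rtimes G$, twist by this extension, and take the Fong--Reynolds correspondent in $\Gamma$. The resulting block $b'$ is basically Morita equivalent to $b$ and covers $c_N$.

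Since $[W,\tilde N]\le Y$, the subgroup $Y\times\tilde N$ is normal in $\Gamma$. Its blocks covering $c_N$ are nilpotent by 2.4.3. Applying 2.1.1 to $b'$ gives $L$ with $n(L)\le n(\Gamma/Y\tilde N)=n(G/N)$.
\end{proof}

We now turn to groups without components. Step~2 below is a block-theoretic analogue of a theorem of Isaacs and Navarro \cite{IN} on irreducible induction under coprime action.

\begin{lem}\label{Constrained}
Assume that $Z=\bO_{p'}(G)$ is central, and that $Q=\bO_p(G)$ satisfies $C_G(Q)\le QZ$. Assume also that Theorem~\ref{Main} holds for all groups $U/R$, where $QZ\le U\le G$ and $R$ is a normal $p$-subgroup of $U$ containing $Q$. If a block $b$ of $G$ satisfies {\rm(I)}, then $G/Z$ is a $p$-group.
\end{lem}

\begin{proof}
Let $P$ be a Sylow $p$-subgroup of $G$, and let $\lambda\in\Irr(Z)$ lie under $b$. Every subgroup containing $QZ$ has exactly one block over $\lambda$, and this block has maximal defect. All characters and blocks of groups containing $Z$ are taken over $\lambda$ in this proof. Bars denote images modulo $Q$.

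\medskip\noindent{\bf Step 1.} Let $\nu$ be the restriction to $Q$ of a linear character of $P$, and set $T=G_\nu$. Then every block $f$ of $k\bar T$ of maximal defect is nilpotent, and $f\cdot{}^gf=0$ for all $g\in\bar G\setminus\bar T$.

\smallskip
Since $\nu$ extends to $P$, it extends to a linear character $\hat\nu$ of $T$ of $p$-power order. For $\gamma\in\Irr_0(f)$, the character $(\hat\nu\gamma)^G$ is irreducible of $p'$-degree. So $(\gamma^0)^{\bar G}$ is irreducible. In particular $f$ satisfies (I), and is therefore nilpotent. Its simple module induces to a simple $k\bar G$-module of $p'$-dimension. The latter lies in a block of maximal defect, which is nilpotent by the case $\nu=1$.

In both blocks, the projective indecomposable module has length $|\bar P|$, and its endomorphism algebra has dimension $|\bar P|$. Hence the first of these modules induces to the second, and $\dim f(k\bar G)f=\dim k\bar Tf$. As $f(k\bar G)f=k\bar Tf\oplus f\,k[\bar G\setminus\bar T]\,f$, we obtain $fgf=0$ for $g\notin\bar T$.

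\medskip\noindent{\bf Step 2.} If $Q\le R\trianglelefteq P$, then the block of $M=N_G(R)$ satisfies (I).

\smallskip
Let $\chi\in\Irr(M)$ have $p'$-degree. Then $\chi_P$ has a linear constituent, so $\chi$ lies over some $\nu$ as in Step~1. Thus $\chi=(\hat\nu\gamma)^M$, where $\gamma\in\Irr(N_{\bar T}(\bar R))$ has $p'$-degree. Let $f_1$ be the block of $\gamma$ and set $f=f_1^{\bar T}$. Then $f$ has maximal defect and $\Br_{\bar R}(f)f_1=f_1$. Since $f$ is nilpotent, so is $f_1$. Hence $\gamma^0$ is afforded by a simple module $V$.

Applying $\Br_{\bar R}$ to Step~1 gives $f_1\cdot{}^gf_1=0$ for $g\in\bar M\setminus\bar T$. So the conjugates of $f_1$ project the induced module $\bigoplus_g g\otimes V$ onto its summands. Any nonzero submodule therefore contains one summand, and then all of them. Thus $\chi^0$ is irreducible.

\medskip
Suppose that $G\ne PZ$. Choose $R$ maximal subject to $Q\le R\trianglelefteq P$ and $M=N_G(R)\ne PZ$. Then $R=\bO_p(M)$. A block with a normal defect group that satisfies (I) is nilpotent \cite[Theorem~5.2]{MN}. If $R=P$, this would give $M=PC_G(P)=PZ$. So $R<P$. Choose $R_1\trianglelefteq P$ containing $R$ with index $p$. Then $N_G(R_1)=PZ$.

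\medskip\noindent{\bf Step 3.} The group $M/RZ$ has a nilpotent normal $p$-complement $K\neq1$.

\smallskip
The character $(1_P\times\lambda)^M$ has a constituent of $p'$-degree, so $M/R$ has a block $h$ of maximal defect. By Step~2 and the hypothesis, $h$ is nilpotent. Let $\bZ(P/R)\le U\le P/R$. Then $U$ contains $R_1/R$, so $C_{M/R}(U)\le PZ/R$. This centralizer has only one block over $\lambda$. Hence the $h$-Brauer pair with first component $U$ is unique, and $N_{M/R}(U)/C_{M/R}(U)$ is a $p$-group. By Alperin's fusion theorem and Frobenius' theorem, $M/R$ is $p$-nilpotent. The group $R_1/R$ of order $p$ acts on $K$ without nontrivial fixed points, so $K$ is nilpotent by Thompson's theorem.

\medskip\noindent{\bf Step 4.} The final contradiction.

\smallskip
Since $C_M(R)\le RZ$, the group $K$ acts faithfully on $R/\Phi(R)$. Let $R_0/\Phi(R)$ be its subgroup of fixed points, and let $V$ be the socle of the $M$-module $\Irr(R/R_0)$. By coprime action $K$ is faithful on $V$. So is $M/RZ$, because $\bO_p(M/RZ)=1$.

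The theorem of Dolfi and Navarro \cite{DN} applies to any finite, faithful, completely reducible module in characteristic $p$ for a group with a nontrivial nilpotent normal $p$-complement $K$. It provides a vector $\nu$ fixed by a given Sylow $p$-subgroup with $|K:K_\nu|^2>|K|$. Take such a $\nu\in C_V(P)$.

By the Frattini argument, $M/R_0$ splits over $R/R_0$. So $\nu$ extends to a linear character $\mu$ of $P$. Let $\chi$ be an irreducible constituent of $(\mu\times\lambda)^M$ of $p'$-degree. Then $\chi(1)\ge|K:K_\nu|$. By Step~2, $\chi^0$ is an irreducible Brauer character of $M/R$. Having $p'$-degree, it restricts irreducibly to the normal $p$-complement of $M/R$, which is a central extension of $K$. Hence $\chi(1)^2\le|K|$, a contradiction.
\end{proof}

\begin{prop}\label{Reduction}
Proposition~\ref{Quasi} implies Theorem~\ref{Main}.
\end{prop}

\begin{proof}
Let $b$ be a non-nilpotent block of $G$ satisfying (I), with $(n(G),|G:\bO_{p'}(\bZ(G))|)$ minimal in the lexicographic order. We may assume that $b$ is faithful. By the Fong--Reynolds correspondence, every block of a normal subgroup covered by $b$ is $G$-invariant. By 2.1.1, the group $Z=\bO_{p'}(G)$ is central. In particular, the blocks of the components of $G$ that lie under $b$ are faithful.

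If $G$ has a component, then Lemma~\ref{Component}, Proposition~\ref{Quasi} and Lemmas~\ref{Cover} and~\ref{Duality} produce a smaller counterexample. So $\mathbf F^*(G)=Q\times Z$ with $Q=\bO_p(G)$, and $C_G(Q)\le QZ$. We have $Q\ne1$, since otherwise $G=Z$. By minimality, Lemma~\ref{Constrained} applies. Thus $G/Z$ is a $p$-group and $b$ is nilpotent, a contradiction.
\end{proof}

\section{Blocks of quasisimple groups}

We begin with a congruence. Its proof adapts that of \cite[Theorem~1.1]{KLN}, with one projective module in place of the regular module.

\begin{lem}\label{Congruence}
Let $b$ be a block with defect group $P$. Then $\Irr_0(b)$ is partitioned into sets of size $|P:\foc(b)|$, on each of which $\chi^0$ is constant. If $b$ is not nilpotent and $\varphi\in\IBr(b)$ has height zero, then
\[
\sum_{\chi\in\Irr_0(b)}d_{\chi\varphi}\,\chi(1)_{p'}\equiv0\pmod{p\,|P:\foc(b)|}.
\]
\end{lem}

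\begin{proof}
Let $i$ be a source idempotent, $A$ the source algebra, $Q$ the hyperfocal subgroup and $\mathcal D$ the hyperfocal subalgebra. Thus $A$ is a crossed product of $\mathcal D$ with $P/Q$. Let $\mathcal V$ be the set of $P$-stable irreducible characters of $\mathcal D$ of $p'$-degree. The following facts are proved in \cite[Sections~2 and~3]{KLN}. Restriction maps $\Irr_0(b)$ onto $\mathcal V$, with fibers of size $|P:\foc(b)|$. There is a unit $u$ such that $\chi(i)\equiv u\chi(1)/|G:P|_p$ modulo $J(\cO)$ for all $\chi\in\Irr(b)$. Finally, $\mathcal D$ is projective over $\cO Q$.

Since $P/Q$ is a $p$-group, each simple $\mathcal D$-module lies under a unique simple $A$-module, with multiplicity one. This proves the first assertion. The congruence for $\chi(i)$ extends linearly to Brauer characters. So the simple $A$-module attached to $\varphi$ has $p'$-dimension, and it restricts to a $P$-stable simple $\mathcal D$-module $U$.

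If $b$ is not nilpotent, then $Q\ne1$. Hence $p$ divides the rank $\sum_{\xi\in\Irr(\mathcal D)}d_{\xi U}\xi(1)$ of the projective cover of $U$. The characters outside $\mathcal V$ contribute a multiple of $p$. So $p$ divides $\sum_{\xi\in\mathcal V}d_{\xi U}\xi(1)$, and the result follows.
\end{proof}

\begin{lem}\label{Count}
Let $N\trianglelefteq H$ have $p$-power index, and let $c$ be an $H$-invariant non-nilpotent block of $N$. Let $\mathcal X$ be the set of characters in $\Irr_0(c)$ that extend to $H$. Then $\mathcal X\neq\varnothing$. Let $\Omega\subseteq\IBr(c)$ be an $H$-stable set that contains all or none of the constituents of $\theta^0$ for each $\theta\in\mathcal X$. Let $\mathcal X(\Omega)$ be the set of those $\theta$ for which it contains all. Then
\[
\sum_{\theta\in\mathcal X(\Omega)}\theta(1)_{p'}^2\equiv0\pmod p.
\]
\end{lem}

\begin{proof}
The block $b$ of $H$ covering $c$ is not nilpotent, and it has a defect group $P$ with $H=PN$. Comparing $p$-parts of degrees shows that restriction maps $\Irr_0(b)$ onto $\mathcal X$. The fibers have size $|H:H'N|$, which divides $|P:\foc(b)|$.

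Set $m_\varphi=\sum_{\theta\in\mathcal X}d_{\theta\varphi}\theta(1)_{p'}$. The sum in the statement equals $\sum_{\varphi\in\Omega}m_\varphi\varphi(1)/|H:P|_p$. The terms of positive height are divisible by $p$, and so is the contribution of each nontrivial $H$-orbit. If $\varphi$ is $H$-invariant of height zero, it extends uniquely to $H$, and Lemma~\ref{Congruence} gives $p\mid m_\varphi$.
\end{proof}

For the rest of this section, $\bG$ is a simple simply connected algebraic group in characteristic $\ell\ne p$, with a Steinberg endomorphism $F$ such that $S=\bG^F$ is quasisimple. Let $\bG\le\tilde\bG$ be the standard regular embedding, with $\tilde\bG=\bG$ if $\bZ(\bG)=1$. Set $\tilde S=\tilde\bG^F$. The group $E$ of field and graph automorphisms acts on $\tilde S$. We refer to \cite{CE,GM} for Deligne--Lusztig theory.

Let $\tilde b$ be a block of $\tilde S$ in $\cE_p(\tilde S,s)$, where $s$ is a semisimple $p'$-element. Set
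\[
\bC=C_{\tilde\bG^*}(s),\qquad \bL^*=C_{\tilde\bG^*}(\bZ^\circ(\bC)),\qquad \Xi=\Irr(\tilde b)\cap\cE(\tilde S,s).
\]
The group $\bC$ is connected. Since $s$ is an isolated $p'$-element of $\bL^*$, the quotient $\bZ(\bC)/\bZ(\bL^*)$ is a $p'$-group. Let $\bL$ be dual to $\bL^*$ and set $L=\bL^F$. By \cite{BR}, Lusztig induction gives a Morita equivalence between a block $b_L$ of $L$ and $\tilde b$.

Each $\chi\in\Irr(\tilde b)$ lies in $\cE(\tilde S,st)$ for a $p$-element $t\in\bC^F$. We say that $\chi$ is of \emph{central type} if $t\in\bZ(\bC)$, and of \emph{Levi type} if $C_\bC(t)$ is a proper Levi subgroup of $\bC$. In $b_L$, the characters of central type become the twists of the members of $\Xi$ by linear characters of $p$-power order.

Let $a(\chi)$ and $A(\chi)$ be the valuation and the degree of the degree polynomial of $\chi$ \cite[Definition~2.3.25]{GM}. This polynomial is a linear combination, with coefficients depending only on the polynomial orders of the tori, of the numbers $\langle\chi,R_{\mathbf T}^{\tilde\bG}({\rm reg}_{\mathbf T^F})\rangle$. The functions $R_{\mathbf T}^{\tilde\bG}({\rm reg}_{\mathbf T^F})$ are supported on unipotent elements, which are $p$-regular and lie in $S$. So the degree polynomial is a linear, $\Aut(S)$-invariant function of $(\chi_S)^0$. We obtain:

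\medskip\noindent$(*)$ \emph{If all constituents of $(\chi_S)^0$ and $(\chi'_S)^0$ lie in one $\Aut(S)$-orbit, then $a(\chi)=a(\chi')$ and $A(\chi)=A(\chi')$.}

\medskip
Write $\rho\prec\chi$ if $a(\rho)\ge a(\chi)$ and $A(\rho)\le A(\chi)$, with at least one inequality strict. The cell argument in the next lemma is modeled on the proof in \cite{HHM} that characters induced from proper parabolic subgroups are reducible.

\begin{lem}\label{Weyl}
Let $W_I$ be a proper parabolic subgroup of a Weyl group $W$. Let $\phi\in\Irr(W_I)$, and let $\phi'$ be an irreducible constituent of $\phi^W$. Then Lusztig's $a$-function satisfies $a(\phi')\ge a(\phi)$ and $a(\phi'\otimes{\rm sgn})\ge a(\phi\otimes{\rm sgn})$, and at least one inequality is strict.
\end{lem}

\begin{proof}
We use the standard properties of cells \cite[Chapters~4 and~5]{Lu}. They give both inequalities. Let $\phi$ belong to the two-sided cell of $w\in W_I$, and let $w_I$ and $w_0$ be the longest elements of $W_I$ and $W$. Suppose that both inequalities are equalities. Then $\phi'$ belongs to the two-sided cell of $w$ in $W$, and $\phi'\otimes{\rm sgn}$ to that of $w_Iw$. So $w$ and $w_0w_Iw$ lie in the same two-sided cell.

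The lengths of $w_0w_I$ and $w$ add, so $w_0w_Iw\le_Lw$. The two elements therefore lie in the same left cell, and have the same right descent set. But a simple reflection outside $I$ is a right descent of $w_0w_Iw$ and not of $w$.
\end{proof}

\begin{lem}\label{Width}
Let $\chi\in\Irr(\tilde b)$ be of Levi type. Then there are integers $n_\rho$ such that
\[
\chi^0=\sum_{\rho\in\Xi}n_\rho\rho^0\quad\text{and}\quad\chi(1)=\sum_{\rho\in\Xi,\ \rho\prec\chi}n_\rho\rho(1).
\]
\end{lem}

\begin{proof}
Let $\bM$ be dual to $\bM^*=C_{\tilde\bG^*}(\bZ^\circ(C_\bC(t)))$. Then $C_{\bM^*}(s)=C_\bC(t)$, and $s$ is isolated in $\bM^*$. As above, $t\in\bZ(\bM^*)$. Hence $\chi=\pm R_\bM^{\tilde\bG}(\hat t\psi)$ for some $\psi\in\cE(\bM^F,s)$, where $\hat t$ is a linear character of $p$-power order. Set $f=\pm R_\bM^{\tilde\bG}(\psi)\in\mathbb Z\cE(\tilde S,s)$, with the same sign. Then $f^0=\chi^0$. Let $f_1=\sum n_\rho\rho$ be the part of $f$ in $\tilde b$. The first equality follows.

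The multiplicities of an element of $\mathbb Z\cE(\tilde S,s)$ in Deligne--Lusztig characters depend only on its values at $p$-regular elements. This is because the sum of the $R_{\mathbf T}^{\tilde\bG}(\hat s\tau)$, over the characters $\tau$ of $p$-power order, vanishes at $p$-singular elements. So $f_1$ and $f$ have the same uniform projection.

Let $W_I<W$ be the Weyl groups of $C_\bC(t)$ and $\bC$. By \cite[Theorem~4.23]{Lu}, Lusztig series are partitioned into families, and the uniform almost character of $\phi\in\Irr(W)$ lies in the span of the family of $\phi$. In particular, uniform projection respects families. The projection of $\psi$ involves only almost characters from one family $\mathcal F$ of $W_I$. So the projection of $f_1$ involves only those of constituents $\phi'$ of $\phi^W$ with $\phi\in\mathcal F$. The part of $f_1$ in a family containing no such $\phi'$ has zero uniform projection, and hence degree zero.

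Let $N$ be the number of positive roots of $\bG$. If $\rho$ lies in the family of such a $\phi'$, then $a(\rho)=a(\phi')$ and $A(\rho)=N-a(\phi'\otimes{\rm sgn})$. Likewise $a(\chi)=a(\phi)$ and $A(\chi)=N-a(\phi\otimes{\rm sgn})$. So $\rho\prec\chi$ by Lemma~\ref{Weyl}.
\end{proof}

We call $\tilde b$ \emph{semisimple} if it contains the semisimple character of $\cE(\tilde S,s)$, that is, the Jordan correspondent of the trivial character.

\begin{lem}\label{Bad}
Assume that $F$ is a Frobenius endomorphism, that $p$ is bad for $\bL$, and that $\tilde b$ has positive defect and is not semisimple.
\itm{3.5.1} If $\chi\in\Irr(\tilde b)$ is neither of central nor of Levi type, then $\bC$ has type $E_8$, $p\le3$ and $A(\chi)\ge102$.
\itm{3.5.2} If $p\le3$, then $A$ attains its minimum on $\Xi$ at a unique character $\rho_*$, and $\rho_*$ has height zero. If moreover $\bC$ has type $E_8$, then $A(\rho_*)\le94$.
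\end{lem}

\begin{proof}
By \cite[Theorem~1]{KM2}, Jordan decomposition sends the unipotent characters of a block of $C_\bC(t)^F$ into one block of $\tilde S$. The only exceptions are certain non-principal blocks arising for $\bG$ of type $E_8$, which are sent into a pair of twin blocks. All semisimple characters in $\cE_p(\tilde S,s)$ lie in one block \cite{Hi}. So the Jordan correspondent of any $\chi\in\Irr(\tilde b)$ lies in a non-principal unipotent block of $C_\bC(t)^F$. We use the lists of unipotent blocks in \cite{En} and \cite[Theorems~21.14 and~22.9]{CE}. They show first that $\bG$ has exceptional type.

Suppose that $C_\bC(t)$ is not a Levi subgroup of $\bC$. If $p=2$, then a non-principal unipotent block requires an exceptional factor in $C_\bC(t)$. This leaves only $E_7A_1$ in $E_8$.

If $p$ is odd, then $t$ has a non-Levi centralizer in an exceptional factor of $\bC$. For $p=5$ this centralizer has type $A_4^2$. For $p=3$ its type is one of
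\[
A_2,\quad A_2^2,\quad A_2^3,\quad A_2^3A_1,\quad A_5A_2,\quad A_8,\quad E_6A_2,
\]
and any other factor of $\bC$ has type $A_1$. Since $t$ is $F$-fixed, each factor of type $A_m$ with $m\ge2$ has the form $A_m^\varepsilon(q^j)$ with $p\mid q^j-\varepsilon$. Such a factor has one unipotent $p$-block, and so has $A_1$ for $p=3$. This leaves only $E_6A_2$ in $E_8$.

In the two remaining cases, $120-A(\chi)$ is the $a$-value of the Alvis--Curtis dual of the Jordan correspondent. Up to Ennola duality, that character lies in the series of $E_6[\theta^{\pm1}]$ in $E_7A_1$, or of the cuspidal character of $D_4$ in $E_6A_2$. So $120-A(\chi)$ is at most $16+1$ or $15+3$. This proves 3.5.1.

Now let $p\le3$. Blocks are parametrized by $e$-cuspidal pairs of quasi-central defect, where $e\in\{1,2\}$; see \cite{En}, \cite[Theorem~1.2]{KM1} and \cite[Sections~3 and~4]{KM2}. This parametrization matches $\tilde b$ with a single unipotent block $d$ of $\bC^F$. The degree polynomials of $\Xi$ are those of the unipotent characters of $d$, multiplied by a fixed polynomial; twin blocks do not affect this.

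We claim that $d$ has a unique unipotent character with minimal $A$, and that it has height zero in $d$. It suffices to consider one simple factor. In a principal block we take the trivial character. For the other blocks, Ennola duality allows us to assume $e=1$. The unipotent characters of $d$ then consist of the Harish-Chandra series of a cuspidal pair $(\bM,\mu)$ of central defect, together with some cuspidal characters in type $E_8$. The defect groups have order $|\bZ^\circ(\bM)^F|_p|W|_p$, where $W$ is the relative Weyl group.

Take the character attached to the index representation of the Hecke algebra. Its Schur element is the Poincar\'e polynomial. This has larger degree than all other Schur elements, and its value has $p$-part $|W|_p$. In type $E_8$, the series of $D_4$, $E_6[\theta^{\pm1}]$ and $E_7[\pm\xi]$ give $A=57$, $83$ and $94$, whereas cuspidal characters have $A=104$. The claim follows.

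Let $\rho_*\in\Xi$ be the corresponding character. If $\bC$ has type $E_8$, then $\tilde b$ is unipotent and we are done. Otherwise 3.5.1 and Lemma~\ref{Width} show that every degree in $\tilde b$ is an integral combination of degrees from $\Xi$. So $\rho_*$ has height zero in $\tilde b$.
\end{proof}

\begin{prop}\label{Lie}
Let $X$ be a central quotient of $S$, and let $c$ be as in Proposition~\ref{Quasi}. If $S$ is a Suzuki or Ree group, assume that $c$ is semisimple. Then Proposition~\ref{Quasi} holds for $c$.
\end{prop}

\begin{proof}
Let $b$ be the block of $S$ dominating $c$. Then $\Aut(X)_c=\Aut(S)_b$. Let $E_p$ be a Sylow $p$-subgroup of the stabilizer in $E$ of the $\tilde S$-orbit of $b$. The blocks of $\tilde S$ covering $b$ form one orbit under the $p'$-part $\Lambda$ of $\Irr(\tilde S/S)$. So we may choose one of them, $\tilde b$, to be $E_p$-stable. Then $E_p$ is a Sylow $p$-subgroup of the stabilizer $\Gamma_{\tilde b}$ of $\tilde b$ in $\Gamma=\Lambda\rtimes E$.

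Set $Z_p=\bO_p(\bZ(\tilde S))$. Let $\mathcal Y$ be the set of $E_p$-invariant characters in $\Irr_0(\tilde b)$ that are trivial on $Z_p$. It is not empty, as it contains the restrictions of the height zero characters of the corresponding block of $\tilde SE_p/Z_p$.

\medskip\noindent{\bf Step 1.} For $\chi\in\mathcal Y$, each constituent of $\chi_S$ is $\Aut(S)$-conjugate to an admissible character of $c$.

\smallskip
By \cite[Theorem~A]{Sp}, some constituent $\theta$ satisfies $(\tilde SE)_\theta=\tilde S_\theta E_\theta$ and extends to $SE_\theta$. In particular $E_p\le E_\theta$. Let $S_p/S$ be the Sylow $p$-subgroup of $\tilde S/S$. Characters in Lusztig series of $p'$-elements have $\tilde S$-orbits of $p'$-length, so $S_p$ stabilizes $b$. As $\tilde S/S$ is abelian, the defect groups of $\tilde b$ cover $S_p/S$. By 2.1.2, $\theta$ has height zero and is $S_p$-invariant.

Restriction from $\tilde S$ to $S$ is multiplicity-free. So the Clifford correspondent of $\chi$ restricts to an $E_p$-invariant extension of $\theta$ to $S_p$. Since $\theta$ extends to $SE_p$, this extension extends further to $S_pE_p$ \cite[Lemma~6.8]{N2}. The quotient of $S_pE_p$ by $Z_p\ker\theta$ is a copy of $X.R$, which proves Step~1.

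\medskip
By Lemma~\ref{Orbit}, the constituents of $(\chi_S)^0$ therefore lie in one $\Aut(S)$-orbit. Write $\chi\sim\chi'$ when $\chi,\chi'\in\mathcal Y$ give the same orbit.

\medskip\noindent{\bf Step 2.} It suffices to find a $\sim$-class $\mathcal Y_*$ whose members are all of central type, such that $\mathcal Y_*\cap\Xi$ consists of a $p'$-number of characters of equal degree.

\smallskip
Set $L_0=\bO^p(L)Z_p$. The members of $\cE(L,s)$ restrict irreducibly to $L_0$, because twisting by a nontrivial linear character of $p$-power order changes the series. So $b_L$ corresponds to an $L$-invariant block $b_0$ of $L_0/Z_p$.

The block $\tilde b$ determines the pair $(\bL,b_L)$ up to conjugacy. Hence the stabilizer $\hat L$ of this pair in $\tilde SE_p$ satisfies $\hat L/L\cong E_p$, and the bijections given by Lusztig induction are $\hat L$-equivariant. Let $H$ be the fiber product of $\hat L/Z_p$ with a Schur cover of $E_p$. Every $\hat L$-invariant irreducible character of $L/Z_p$ extends to $H$. So the set $\mathcal X$ of Lemma~\ref{Count}, for $L_0/Z_p\trianglelefteq H$ and $b_0$, consists of the restrictions of the characters of $L$ that correspond to $\mathcal Y$.

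The orbit defining $\mathcal Y_*$ determines, through the Morita equivalence, a set $\Omega\subseteq\IBr(b_0)$ as in Lemma~\ref{Count}. Since all members of $\mathcal Y_*$ are of central type, $\mathcal X(\Omega)$ is in bijection with $\mathcal Y_*\cap\Xi$, with proportional degrees. So the congruence in that lemma fails, and $b_0$ is nilpotent. Thus $|\IBr(\tilde b)|=|\IBr(b_L)|=1$, and $\IBr(b)$ is a single $\tilde S_b$-orbit.

\medskip\noindent{\bf Step 3.} A suitable class exists if $\tilde b$ is semisimple, or if $p\le3$ is bad for $\bL$.

\smallskip
Suppose that $\tilde b$ is semisimple, and let $\rho_*$ be the semisimple character in $\Xi$. By the Jordan degree formula, $\rho_*$ has height zero, and $A(\chi)>A(\rho_*)$ unless $\chi$ is of central type with trivial Jordan correspondent. So $\rho_*\in\mathcal Y$. By $(*)$, its class consists of characters of central type and meets $\Xi$ only in $\rho_*$.

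Otherwise take $\rho_*$ from 3.5.2; we may assume that $\tilde b$ has positive defect. By uniqueness $\rho_*\in\mathcal Y$, and its class meets $\Xi$ only in $\rho_*$. Let $\chi\sim\rho_*$. By $(*)$ and Lemma~\ref{Bad}, $\chi$ is of central or of Levi type. In the second case, Lemma~\ref{Width} gives $\rho\in\Xi$ with $\rho\prec\chi$. Then $\rho\prec\rho_*$, contrary to 3.5.2.

\medskip\noindent{\bf Step 4.} A suitable class exists in the remaining cases.

\smallskip
Now either $p$ is good for $\bL$, or $p=5$ and $\bL=\bG$ has type $E_8$. In both cases every character of $\tilde b$ is of central or of Levi type; in the second case this is 3.5.1.

In the first case, the members of $\cE(\tilde S,s)$ are linearly independent on $p$-regular elements, by \cite[Theorem~14.4]{CE} applied to $L$. In the second case, $E_{\tilde b}$ fixes every member of $\Xi$. Indeed, Jordan decomposition is equivariant \cite[Theorem~3.1]{CS}, the simple factors of $\bC$ have distinct types, and no graph automorphism is induced on a factor $D_8$.

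Choose $\chi\in\mathcal Y$ with $A(\chi)-a(\chi)$ minimal. Suppose that $\chi$ is of Levi type. In both cases the coefficients $n_\rho$ of Lemma~\ref{Width} are constant on $E_p$-orbits. Since $\chi$ has height zero, the second equality of that lemma yields an $E_p$-invariant $\rho\in\Xi$ of height zero with $\rho\prec\chi$. This contradicts the choice of $\chi$. By $(*)$, the class $\mathcal Y_*$ of $\chi$ thus consists of characters of central type. Untwisting in $L$, we find $\rho_*\in\mathcal Y_*\cap\Xi$.

Consider the first case. The irreducible Brauer characters of $\tilde S$ over a given $\Aut(S)$-orbit form one $\Gamma$-orbit. So the sums $\sum_{g\in\Gamma}(\rho^g)^0$ for $\rho\in\mathcal Y_*\cap\Xi$ are proportional. By linear independence, $\mathcal Y_*\cap\Xi$ is the set of $E_p$-fixed points in the $\Gamma_{\tilde b}$-orbit of $\rho_*$. This orbit has $p'$-length, so the number of fixed points is prime to $p$.

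In the second case $\Out(S)$ is cyclic. By Lemma~\ref{Orbit}, all members of $\mathcal Y_*\cap\Xi$ have the same reduction, namely the sum over one $\Aut(S)_b$-orbit. They therefore have the same multiplicities in all Deligne--Lusztig characters. As $\bC$ has at most one exceptional factor, at most four of its unipotent characters share these multiplicities \cite[Section~4.5]{GM}. Hence $1\le|\mathcal Y_*\cap\Xi|<5=p$.
\end{proof}

\section{Proof of Theorem \ref{Main}}

By Proposition~\ref{Reduction}, it remains to complete the proof of Proposition~\ref{Quasi}. Throughout this section, $X$ and $c$ satisfy its hypothesis. We may assume that $c$ is not nilpotent. Call two admissible characters \emph{equivalent} if their Brauer constituents lie in the same $\Aut(X)_c$-orbit. Lemmas~\ref{Orbit} and~\ref{Count}, applied to $X\trianglelefteq X.R$, show that admissible characters exist and that
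\[
\sum_{\theta\in\mathcal A}\theta(1)_{p'}^2\equiv0\pmod p\quad\text{for every union $\mathcal A$ of equivalence classes.}\leqno(**)
\]

\begin{lem}\label{Small}
The block $c$ is not principal. Moreover, $\IBr(c)$ is a single $\Aut(X)_c$-orbit in each of the following cases.
\itm{4.1.1} The defect groups are abelian and $R=1$.
\itm{4.1.2} The defect groups and $R$ are cyclic.
\end{lem}

\begin{proof}
The trivial character is equivalent only to itself, so $(**)$ excludes the principal block. In case 4.1.1, all characters of $c$ have height zero \cite[Theorem~1.1]{KM1}, and so are admissible. The decomposition matrix is indecomposable, so Lemma~\ref{Orbit} gives the result.

In case 4.1.2, the Brauer tree has fewer than $p$ edges, so $R$ acts trivially on it. The exceptional multiplicity is prime to $p$. Hence every vertex carries an admissible character, and the same argument applies.
\end{proof}

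\begin{lem}\label{Defining}
The group $X$ is not a central quotient of a quasisimple simply connected group $S=\bG^F$ in characteristic $p$.
\end{lem}

\begin{proof}
Suppose that it is. Since $c$ is neither principal nor of defect zero, it consists of all characters over some $1\ne\lambda\in\Irr(\bZ(S))$, and it has maximal defect \cite[Theorem~6.18]{CE}. As $X$ is perfect, every $R$-invariant character of $p'$-degree in $c$ is admissible.

Assume first that the relative rank is at least two. Let $B=UT$ be a Borel subgroup of $S$. Then $T=\prod_iT_i$, where $i$ runs over the $F$-orbits of simple roots and $T_i$ is the corresponding coroot subgroup. Let $s_i$ be the corresponding reflection in the relative Weyl group.

Choose $i$ so that $\lambda$ factors through the projection $\bZ(S)\to T_i$, as follows. In Bourbaki's numbering, take the node $1$ in types $A_n$, $C_n$ and $E_6$, the node $n$ in type $B_n$, and the node $7$ in type $E_7$. In type $D_n$, including ${\rm SU}_4$ as ${}^2D_3$, take the node $1$ if $\lambda$ factors through the orthogonal group, and a suitable spin node otherwise. Let $j$ be the neighbor of $i$. Then $s_i(T_j)$ projects onto $T_i$, except for the spin node of ${}^2D_n$. There it projects onto $\mathbb F_q^\times\le T_i\cong\mathbb F_{q^2}^\times$, and $\lambda$ is nontrivial on $-1\in\mathbb F_q^\times$.

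Consider the characters $\vartheta$ of $T$ that extend $\lambda$ and factor through $T_i$. Each of them is nontrivial on exactly one coroot subgroup, while $\vartheta^{s_i}$ is nontrivial on both $T_i$ and $T_j$. Their number is prime to $p$. The group $R$ permutes them, once graph automorphisms are composed with the longest element of the Weyl group. So some induced character ${\rm Ind}_B^S\vartheta$ is $R$-invariant. Its degree is prime to $p$, so it has an admissible constituent $\theta$.

Both $\vartheta$ and $\vartheta^{s_i}$ occur in $\theta_B$. Hence the reduction of a lattice affording $\theta$ has $B$-stable lines with each of these characters, and so do suitable composition factors. A simple $kS$-module has exactly one $B$-stable line \cite[Chapter~6]{CE}. The number of coroot subgroups acting nontrivially on that line is invariant under $\Aut(S)$. This contradicts Lemma~\ref{Orbit}.

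In relative rank one, $S$ is ${\rm SL}_2(q)$ or ${\rm SU}_3(q)$, with center of order $m=2$ or $3$. Let $T$ be a torus of order $q+1$ or $q^2-q+1$. Let $\mathcal B$ be the set of constituents of the Deligne--Lusztig characters of $T$ that lie over $\lambda$. They have $p'$-degree, and
\[
\sum_{\theta\in\mathcal B}\theta(1)^2=|S:T|_{p'}^2\,|T|/m^2
\]
is prime to $p$. The characters not fixed by $R$ contribute a multiple of $p$.

By Zsigmondy's theorem, or directly for ${\rm SL}_2(p)$, some prime $r\nmid|\Out(S)|$ divides $q^2-1$, respectively $q^2-q+1$. Divisibility of the degree by $r$ distinguishes $\mathcal B$ from the other characters over $\lambda$. By Lemma~\ref{Orbit}, the admissible members of $\mathcal B$ form a union of equivalence classes. This contradicts $(**)$.
\end{proof}

\begin{lem}\label{Alt}
Proposition~\ref{Quasi} holds if $X$ is $\mathfrak A_n$ or $2.\mathfrak A_n$ with $n\ge7$.
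\end{lem}

\begin{proof}
Let $\kappa$ be the core or bar core of $c$, and $w$ its weight. A partition in the block labels characters of height zero for $\mathfrak S_n$ or $2.\mathfrak S_n$ whenever its hook or bar lengths divisible by $p$ are $p,2p,\dots,wp$; see \cite{Ol}. All partitions chosen below have this property.

Let $p=2$, so that $X=\mathfrak A_n$ and $X.R=\mathfrak S_n$. For admissible $\theta$, the ratio in Lemma~\ref{Orbit} is odd and divides $2$. So $\theta^0$ is irreducible, and equivalent characters have the same reduction. Two characters of $\mathfrak S_n$ with the same reduction modulo $2$ are labeled by equal or conjugate partitions \cite{Wi}. Thus each equivalence class has one element, contrary to $(**)$.

Let $p$ be odd. By 4.1.1 we may assume $w\ge p$. Suppose that $X=\mathfrak A_n$. On an abacus for $\kappa$, choose a runner that does not carry the last bead, and move its lowest bead down by $w$ places. The resulting partition is not self-conjugate, and its hooks of length $p,2p,\dots,wp$ lie in one row. The hook of length $wp$ has a nonempty leg. So both its row and its column contain a hook length with a different $p$-part. This condition implies that the Specht module is reducible \cite{Fa}. Its restriction to $X$ affords an admissible character that is not $\Aut$-irreducible, a contradiction.

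Suppose that $X=2.\mathfrak A_n$ and $p\ge5$. Let $x$ be the lift of order $3$ of a $3$-cycle. If $\theta$ is labeled by the strict partition $\mu$, then $\theta(x)/\theta(1)$ is a nonzero multiple, depending only on $n$, of $\sum_i\mu_i^3-3n^2+2n$ \cite{Iv}. This value is the same for equivalent characters. Adding a $p$-bar increases $\sum_i\mu_i^3$ most when the bar is added to the first row. So within the block the maximum is attained only at $\kappa+(pw)$. The corresponding class consists of one or two characters of equal degree, contrary to $(**)$.

Finally let $X=2.\mathfrak A_n$ and $p=3$. Let $\mu$ be $\kappa$ with a part $3w$ adjoined if $\kappa\ne\varnothing$, and let $\mu=(3w-1,1)$ otherwise. By Lemma~\ref{Orbit}, the spin supermodule of $\mu$ is homogeneous modulo $3$. By \cite[Theorem~1.1]{FM}, such a partition has only one part, or has all its parts in one nonzero residue class modulo $3$, or is a bar core with a part $3$ adjoined, or is one of eight partitions with largest part at most $7$. As $w\ge3$, none of these applies to $\mu$.
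\end{proof}

\begin{lem}\label{Sporadic}
Proposition~\ref{Quasi} holds if $X/\bZ(X)$ is a sporadic group or the Tits group, or if $X$ is an exceptional covering group not treated above.
\end{lem}

\begin{proof}
Let $D$ be a defect group. For odd $p$ we have $R=1$, because outer automorphisms of order $3$ move the relevant central characters. So we may then assume that $D$ is nonabelian.

The block $c$ is induced from a block of $C_X(z)$ with defect group $D$, where $z\in\bZ(D)$ has order $p$, and $z\in D'$ if $D$ is nonabelian. The centralizers and character tables in \cite[Tables~5.3]{GLS} and \cite{At}, and the list in \cite{La} for $p=2$, leave the following non-principal blocks outside 4.1.1. In all of them $|\Out(X)_c|\le2$.

\itm{4.4.1} We have $p=2$, and $D$ is a Klein four group, $D_8$ or $Q_8$; or $D\cong SD_{16}$ and $|\IBr(c)|=3$.
\itm{4.4.2} We have $p=3$, and $X$ is $Co_1$ or the Monster.
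\itm{4.4.3} The block has a height zero character of the degree $m$ shown below. It has defect $7$ for $Ly$, and maximal defect in all other cases.
\[
\begin{array}{c|l}
p&X\ (m)\\ \hline
2&3.M_{22}\ (21),\ 3.J_3\ (2907),\ 3.McL\ (5103),\ 3.Suz\ (429),\ 3.O'N\ (58311),\\
&3.Fi_{22}\ (351),\ 3.Fi_{24}'\ (783),\ Ly\ (45694),\ 3.O_7(3)\ (27),\\
&3_1.U_4(3)\ (729),\ 3_2.U_4(3)\ (729),\ 3.G_2(3)\ (729)\\ \hline
3&2.M_{12}\ (32),\ 2.J_2\ (14),\ 2.Suz\ (220),\ 2.Fi_{22}\ (352),\ 2.Ru\ (28),\\
&2.Co_1\ (2024),\ 2.B\ (96256),\ J_4\ (1333),\ 2.U_6(2)\ (56),\ 2.S_6(2)\ (8),\\
&2.O_8^+(2)\ (8),\ 2.G_2(4)\ (364),\ 2.F_4(2)\ (52),\ 2.{}^2E_6(2)\ (2432)\\ \hline
5&2.HS\ (56),\ 3.McL\ (5103),\ 2.Ru\ (28),\ 2.Co_1\ (2024),\ 2.B\ (96256)\\ \hline
7&3.O'N\ (58311),\ 3.Fi_{24}'\ (783)
\end{array}
\]

If $p=2$ or $\Out(X)_c=1$, then Lemma~\ref{Orbit} shows that admissible characters are irreducible modulo $p$, and equivalent ones have the same reduction. Otherwise the degrees of equivalent characters have ratio $1$, $2$ or $1/2$.

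In case 4.4.3, the degree $m$ occurs once in $c$, except that it occurs twice for $2.Ru$ and $J_4$. If $p$ is odd and $\Out(X)_c\ne1$, then neither $2m$ nor $m/2$ occurs. So $(**)$ fails.

In case 4.4.2, $(**)$ shows that each height zero degree occurs at least three times in $c$. No degree occurs three times in $Co_1$, and only one does in the Monster. So all height zero characters of $c$ have equal degree. For a quasisimple group this forces $c$ to be nilpotent \cite[Theorem~1.5]{KM1}, a contradiction.

In case 4.4.1 there are four height zero characters, and we use the decomposition numbers in \cite{Er}. If $|\IBr(c)|=3$, the four reductions are distinct, contrary to $(**)$. Otherwise $D\cong D_8$, and the reductions are $\varphi,\varphi,\varphi+\varphi',\varphi+\varphi'$. There is one class of subsections of order $4$. Its column of generalized decomposition numbers has entries $\pm1$ at these four characters and $0$ elsewhere. By orthogonality to the column of $\varphi'$, the last two characters have opposite signs. So no automorphism interchanges them. They are therefore admissible and reducible modulo $2$, a contradiction.
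\end{proof}

\begin{proof}[\rm\bf Proof of Proposition \ref{Quasi} and Theorem \ref{Main}]
We use the classification of finite simple groups, regarding $\mathfrak A_5$ and $\mathfrak A_6$ as ${\rm PSL}_2(5)$ and ${\rm PSL}_2(9)$. By Proposition~\ref{Lie} and Lemmas~\ref{Defining}--\ref{Sporadic}, only the non-semisimple blocks of Suzuki and Ree groups in non-defining characteristic remain. These have cyclic defect groups. This is clear for ${}^2B_2$, and for ${}^2G_2$ with $p$ odd, since the Sylow subgroups are cyclic. For ${}^2G_2$ with $p=2$ they have defect zero, and for ${}^2F_4$ see \cite{Ma}. The outer automorphism groups are cyclic, so 4.1.2 applies. This proves Proposition~\ref{Quasi}, and Theorem~\ref{Main} follows from Proposition~\ref{Reduction}.
\end{proof}

\section{Proof of Theorems \ref{Main1} and \ref{Main2}}

\begin{proof}[\rm\bf Proof of Theorem \ref{Main1}]
If $b$ is nilpotent with defect group $P$, then a Morita equivalence with $\cO P$ matches $\Irr_0(b)$ with the linear characters of $P$. So $\cO Ge_0$ is Morita equivalent to the commutative symmetric algebra $\cO[P/P']$, as noted in \cite[Remark~1.3]{KLN}.

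Conversely, suppose that $\cO Ge_0$ is Morita equivalent to a commutative algebra $C$. Over the field of fractions, $C$ becomes split semisimple. So its irreducible lattices have rank one, and their reductions are simple. The same conclusion on reductions then holds for $\cO Ge_0$, whose irreducible lattices afford exactly the members of $\Irr_0(b)$. By Theorem~\ref{Main}, $b$ is nilpotent. Comparing centers gives $C\cong\cO[P/P']$.
\end{proof}

\begin{proof}[\rm\bf Proof of Theorem \ref{Main2}]
If $b$ is nilpotent, then $\foc(b)=P'$, and there are $|P:P'|$ height zero characters, each lifting the unique Brauer character.

Conversely, assume the equality for $\varphi$. Then $\varphi$ occurs in exactly one set of the partition in Lemma~\ref{Congruence}, with decomposition number $1$. If $\chi$ belongs to that set, the sum in the lemma equals $|P:\foc(b)|\,\chi(1)_{p'}$. This is not divisible by $p\,|P:\foc(b)|$, so $b$ is nilpotent.
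\end{proof}

\begin{thebibliography}{99}\small\setlength{\itemsep}{0pt}
\bibitem{BR} C. Bonnaf\'e, R. Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig, Publ. Math. IH\'ES 97 (2003).
\bibitem{BP} M. Brou\'e, L. Puig, A Frobenius theorem for blocks, Invent. Math. 56 (1980).
\bibitem{CE} M. Cabanes, M. Enguehard, \emph{Representation Theory of Finite Reductive Groups}, Cambridge, 2004.
\bibitem{CS} M. Cabanes, B. Sp\"ath, Equivariance and extendibility in finite reductive groups with connected center, Math. Z. 275 (2013).
\bibitem{CM} M. Cohen, S. Montgomery, Group-graded rings, smash products, and group actions, Trans. Amer. Math. Soc. 282 (1984).
\bibitem{At} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker, R. A. Wilson, \emph{Atlas of Finite Groups}, Oxford, 1985.
\bibitem{DN} S. Dolfi, G. Navarro, Large orbits of elements centralized by a Sylow subgroup, Arch. Math. 93 (2009).
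\bibitem{En} M. Enguehard, Sur les $l$-blocs unipotents des groupes r\'eductifs finis quand $l$ est mauvais, J. Algebra 230 (2000).
\bibitem{Er} K. Erdmann, \emph{Blocks of Tame Representation Type and Related Algebras}, Lecture Notes in Math. 1428, Springer, 1990.
\bibitem{Fa} M. Fayers, Reducible Specht modules, J. Algebra 280 (2004).
\bibitem{FM} M. Fayers, L. Morotti, On the irreducible spin representations of symmetric and alternating groups which remain irreducible in characteristic $3$, Represent. Theory 27 (2023).
\bibitem{GM} M. Geck, G. Malle, \emph{The Character Theory of Finite Groups of Lie Type}, Cambridge, 2020.
\bibitem{GLS} D. Gorenstein, R. Lyons, R. Solomon, \emph{The Classification of the Finite Simple Groups, Number 3}, Amer. Math. Soc., 1998.
\bibitem{Hi} G. Hiss, Regular and semisimple blocks of finite reductive groups, J. London Math. Soc. 41 (1990).
\bibitem{HHM} G. Hiss, W. J. Husen, K. Magaard, Imprimitive irreducible modules for finite quasisimple groups, Mem. Amer. Math. Soc. 234 (2015).
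\bibitem{IN} I. M. Isaacs, G. Navarro, Character correspondences and irreducible induction and restriction, J. Algebra 140 (1991).
\bibitem{Iv} V. N. Ivanov, Gaussian limit for projective characters of large symmetric groups, J. Math. Sci. 121 (2004).
\bibitem{JZZ} F. Jiang, K. Zhang, Y. Zhou, Blocks with a single automorphism orbit of irreducible Brauer characters, arXiv:2604.09161.
\bibitem{KLN} R. Kessar, M. Linckelmann, G. Navarro, A characterisation of nilpotent blocks, Proc. Amer. Math. Soc. 143 (2015).
\bibitem{KM1} R. Kessar, G. Malle, Quasi-isolated blocks and Brauer's height zero conjecture, Ann. of Math. 178 (2013).
\bibitem{KM2} R. Kessar, G. Malle, Jordan correspondence and block distribution of characters, arXiv:2311.13510.
\bibitem{KP} B. K\"ulshammer, L. Puig, Extensions of nilpotent blocks, Invent. Math. 102 (1990).
\bibitem{La} P. Landrock, The non-principal $2$-blocks of sporadic simple groups, Comm. Algebra 6 (1978).
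\bibitem{Lu} G. Lusztig, \emph{Characters of Reductive Groups over a Finite Field}, Princeton, 1984.
\bibitem{Ma} G. Malle, Die unipotenten Charaktere von ${}^2F_4(q^2)$, Comm. Algebra 18 (1990).
\bibitem{MN} G. Malle, G. Navarro, Blocks with equal height zero degrees, Trans. Amer. Math. Soc. 363 (2011).
\bibitem{MNS} G. Malle, G. Navarro, B. Sp\"ath, On blocks with one modular character, Forum Math. 30 (2018).
\bibitem{Mu} M. Murai, Block induction, normal subgroups and characters of height zero, Osaka J. Math. 31 (1994).
\bibitem{N1} G. Navarro, \emph{Characters and Blocks of Finite Groups}, Cambridge, 1998.
\bibitem{N2} G. Navarro, \emph{Character Theory and the McKay Conjecture}, Cambridge, 2018.
\bibitem{OT} T. Okuyama, Y. Tsushima, Local properties of $p$-block algebras of finite groups, Osaka J. Math. 20 (1983).
\bibitem{Ol} J. B. Olsson, \emph{Combinatorics and Representations of Finite Groups}, Universit\"at Essen, 1993.
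\bibitem{Pa} H. Pahlings, Normal $p$-complements and irreducible characters, Math. Z. 154 (1977).
\bibitem{PZ} L. Puig, Y. Zhou, Glauberman correspondents and extensions of nilpotent block algebras, J. London Math. Soc. 85 (2012).
\bibitem{Sp} B. Sp\"ath, Extensions of characters in type D and the inductive McKay condition, II, Invent. Math. (2025).
\bibitem{Wi} M. Wildon, Character values and decomposition matrices of symmetric groups, J. Algebra 319 (2008).
\bibitem{ZZ} K. Zhang, Y. Zhou, Blocks with one simple module and solvable groups, arXiv:2611.29140.
\end{thebibliography}

\end{document}
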